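\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\usepackage[left=2.5cm,right=2.5cm,top=3cm]{geometry}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\OF}{{\mathfrak o}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\title{On counting Siegel cusp forms of non-cohomological weight\\ in every degree}
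\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that the space of Siegel cusp forms of degree $n\ge2$, fixed level and weight $\lambda_1\ge\dots\ge\lambda_n$ with $\lambda_n\le n$ has dimension $O(\lambda_1^{n^2-2})$, uniformly in $\lambda$. More generally, on every face of the cone of such weights we save a full power of the smallest growing gap over the volume bound. For the weight $\det^n\otimes\Sym^j$ the result is sharp: at sufficiently deep level the dimension has exact order $j^{2n-2}$.
\end{abstract}

\tableofcontents

\section{Introduction}

A Siegel cusp form of degree $n$ and weight $\lambda=(\lambda_1,\dots,\lambda_n)$ generates a lowest weight module $\pi_\lambda$ of $\Sp(2n,\R)$. The dimension of the space $S_\lambda(\Gamma)$ of such forms is the multiplicity of $\pi_\lambda$ in the cuspidal spectrum of $\Gamma$. If $\lambda_n>n$, then $\pi_\lambda$ is in the discrete series, and the trace formula counts these forms. If $\lambda_n\le n$, then $\pi_\lambda$ has Plancherel measure zero and the main term disappears. The critical case is $\lambda_n=n$, where $\pi_\lambda$ is a limit of discrete series. It is tempered, and it does not contribute to the cohomology of any algebraic local system.

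For $n=2$, this is the weight $k=2$ left open by Roy, Schmidt and Yi \cite{RSY}. Using the Plancherel density theorem \cite{Shin}, they count representations of weight $\det^k\otimes\Sym^j$ for $k\ge3$, and their main term carries the factor $k-2$. In this paper we bound the count in the missing weights, for every $n$.

\begin{definition}\label{def}
Let $n\ge2$, and let $I$ be a non-empty subset of $\{1,\dots,n-1\}$. Let $\omega_i=(1,\dots,1,0,\dots,0)\in\Z^n$, with $i$ ones.
\begin{enumerate}
\item $\Lambda_I$ is the set of weights $\mu=\sum_{i\in I}a_i\omega_i$ with integers $a_i\ge0$.
\item For $\mu\in\Lambda_I$ we put $m(\mu)=1+\min_{i\in I}a_i$.
\item $V_\mu$ is the irreducible algebraic representation of $\Sp(2n)$ with highest weight $\mu$.
\end{enumerate}
\end{definition}

Fix a congruence subgroup $\Gamma$ and a weight $\tau$, and let $\mu$ run through $\Lambda_I$. If $\tau_n>n$, the formal degree of $\pi_{\tau+\mu}$ has the order of $\dim V_\mu$; we call this the volume bound. Our main result, Theorem~\ref{main}, is that
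\begin{equation}\label{intro1}
\dim S_{\tau+\mu}(\Gamma)\ll\frac{\dim V_\mu}{m(\mu)}\qquad\text{if }\tau_n\le n,
\end{equation}
with a constant independent of $\mu$. It implies that $\dim S_\lambda(\Gamma)\ll\lambda_1^{n^2-2}$ for all $\lambda$ with $1\le\lambda_n\le n$ (Corollary~\ref{uniform}). In Theorem~\ref{sharp} we show that \eqref{intro1} is attained in every degree: for all sufficiently small $\Gamma$,
\begin{equation}\label{intro2}
\dim S_{\det^n\otimes\Sym^j}(\Gamma)\asymp j^{2n-2}\qquad(j\to\infty).
\end{equation}

For a tempered representation outside the discrete series, the trace formula is known to save only logarithms. Power savings were obtained by Calegari and Emerton \cite{CE} in $p$-adic towers, and in the weight aspect for $\GL(2)$ by Marshall \cite{Ma} and by Fu \cite{Fu}, whose bound for Bianchi forms is sharp. Fu's theorem is the closest precedent for \eqref{intro1}. These works use Betti cohomology, so they do not apply to limits of discrete series. Duke's bound \cite{Du} for elliptic forms of weight one uses the finiteness of the image of Galois, which fails here. For $n=2$, the spaces in \eqref{intro2} were studied at levels $1$ and $2$ by Cl\'ery, van der Geer and Chenevier \cite{CG}.

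The proof has a $p$-adic half and a real half. In Sect.~\ref{sec2} we recall from Scholze \cite{Sch} and Pilloni--Stroh \cite{PS} that, modulo a power of $p$, the Hodge bundle is pulled back from a flag variety. In Sect.~\ref{sec3} we deduce that $\dim S_{\tau+\mu}/\dim V_\mu$ lies within $O(1/m(\mu))$ of a fixed discrete set. The estimate for ranks used there is modeled on work of Harris \cite{Ha}, Ardakov--Wadsley \cite{AW} and Fu. The idea of linking coherent cohomology to modules over an enveloping algebra through the period map comes from Pan \cite{Pan}; see also \cite{BCGP}. In Sect.~\ref{sec4} we show, by the method of DeGeorge and Wallach \cite{DW}, that the same ratio tends to zero. Together these facts give \eqref{intro1}. The lower bound in \eqref{intro2} is proved in Sect.~\ref{sec5}, which is the only place where Arthur's classification is used.

\section*{Notation}

Let $G=\Sp(2n)$ with $n\ge2$. A \emph{weight} is a non-increasing $\lambda\in\Z^n$; we put $\lambda_{n+1}=0$. Let $S_\lambda(\Gamma)$ be the space of Siegel cusp forms for $\Gamma$ with values in the representation of $\GL(n,\C)$ of highest weight $\lambda$. It is zero unless $\lambda_n\ge1$. The weight $\det^k\otimes\Sym^j$ is $(k+j,k,\dots,k)$. Let $\Gamma(N)$ be the principal congruence subgroup of $G(\Z)$.

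\textbf{Local fields.} Let $p$ be an odd prime, $F$ a finite extension of $\Q_p$, $\OF$ its ring of integers and $\varpi$ a uniformizer. We write $M/\varpi$ and $M/p^3$ for the reductions of a module, sheaf or scheme $M$. Completions are $\varpi$-adic.

\textbf{Flag varieties.} Let $Z=G/Q$ be the $\OF$-scheme of flags $(S_i)_{i\in I}$ of isotropic subspaces with $\dim S_i=i$. Put $\cO(\omega_i)=(\det S_i)^{-1}$ and $\cO(\mu)=\bigotimes\cO(\omega_i)^{a_i}$. Over $F$ we have $V_\mu=H^0(Z_F,\cO(\mu))$. Let $\chi_i$ be the character of $Q$ on the fiber of $\cO(\omega_i)$ at the base point. The $\chi_i$ form a basis of the character group of $Q$.

\section{Siegel cusp forms and the Hodge--Tate map}\label{sec2}

In this section we realize cusp forms as sections of line bundles and choose an integral model.

Let $N=N_0p^m$, where $N_0\ge3$ is prime to $p$. Let $X$ be a smooth projective toroidal compactification, over $F$, of the Siegel variety of level $N$. Let $E$ be the Hodge bundle and $\partial X$ the boundary divisor \cite{FC}. Let $Y\to X$ be the bundle of complete flags $S_1\subset\dots\subset S_n=E^\vee$, and put
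\[
L_i=(\det S_i)^{-1},\qquad L^\lambda=\bigotimes_{i=1}^nL_i^{\lambda_i-\lambda_{i+1}}.
\]
By the Borel--Weil theorem, the direct image of $L^\lambda$ on $X$ is the automorphic bundle of weight $\lambda$. Hence
\begin{equation}\label{sections}
h^0\big(Y,L^\lambda(-\partial X)\big)=c_N\dim S_\lambda(\Gamma(N)),
\end{equation}
where $c_N$ is the number of geometric components of $X$.

We use the following result of Pilloni and Stroh \cite[\S1]{PS}, which extends a construction of \cite{Sch} to the toroidal boundary. \emph{If $m$ and $F$ are large enough, then $X$ has a normal, flat, projective model $\mathcal X$ over $\OF$, and $E$ extends to a vector bundle $\mathcal E$ on $\mathcal X$, such that the Hodge--Tate map induces a surjection}
\begin{equation}\label{HT}
(\cO_{\mathcal X}/p^3)^{2n}\longrightarrow\mathcal E/p^3 .
\end{equation}
Here $\mathcal X$ is a normalized blow-up of the usual model, and $\mathcal E$ is the modified Hodge bundle, spanned by the image of the Hodge--Tate map.

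\begin{proposition}\label{model}
For $m$ and $F$ large enough, there are a flat projective model $\cY$ of $Y$, line bundles $\cL_i$ extending the $L_i$, a morphism $f\colon\cY/p^3\to Z/p^3$, and isomorphisms $f^*\cO(\omega_i)\cong\cL_i/p^3$ for $i\in I$.
\end{proposition}

\begin{proof}
Consider a point of $\mathcal X$ over the integers of a finite extension of $F$, whose generic point is an abelian variety. There \eqref{HT} is the reduction of the Hodge--Tate map of this abelian variety, whose kernel is Lagrangian. So local lifts of the functions expressing the isotropy of the kernel of \eqref{HT} are divisible by $p^3$ at all such points. Since $\mathcal X$ is normal, they are divisible by $p^3$.

Dually, $\mathcal E^\vee/p^3$ is a Lagrangian subbundle of the trivial symplectic bundle. Let $\cY$ be the bundle of complete flags in $\mathcal E^\vee$. Modulo $p^3$ its universal flag is isotropic, and this defines $f$.
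\end{proof}

\section{Counting sections of automorphic line bundles}\label{sec3}

In this section we prove the following theorem. It applies to any flat projective $\OF$-scheme $\cY$ with line bundles $\cL_i$, a morphism $f$ and isomorphisms as in Proposition~\ref{model}. We write $Y$ and $L_i$ for the generic fibers.

\begin{theorem}\label{discrete}
Let $\cG$ be a coherent sheaf on $Y$. There are integers $b(\mu)$ and a constant $C$ such that
\[
\big|h^0(Y,L^\mu\otimes\cG)-b(\mu)\dim V_\mu\big|\le C\,\frac{\dim V_\mu}{m(\mu)}\qquad\text{for all }\mu\in\Lambda_I .
\]
\end{theorem}

\subsection{Ranks of matrices over a completed enveloping algebra}

Let $\fg$ be the Lie algebra of $G$ over $\OF$, and let $\mathfrak t$ be the abelian Lie algebra with basis $(t_i)_{i\in I}$. Put $\fh=p(\fg\oplus\mathfrak t)$, and let $R$ be the completion of $U(\fh)$. Then $R/\varpi=\Sym(\fh/\varpi)$ is a polynomial ring, so $R$ is left and right Noetherian. We let $t_i$ act on $V_\mu$ by $a_i$. Then $V_\mu$ and its lattice $V_\mu^\circ=H^0(Z,\cO(\mu))$ are $R$-modules.

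Let $y_1,\dots,y_d$ be coordinates on the big cell of $Z$. Trivializing each $\cO(\omega_i)$ there by an extremal weight section embeds $V_\mu$ in $F[y]$. An element of $\fg$ acts as $\xi+\sum a_i\phi_i$, where the vector field $\xi$ and the functions $\phi_i$ are polynomial, integral and independent of $\mu$. Put $D_l=p\,\partial/\partial y_l$. It follows that $\delta\in R$ acts on $V_\mu$ by an operator
\begin{equation}\label{operator}
\delta(\mu)=\sum_{\alpha,\beta}c_{\alpha\beta}(pa)\,y^\alpha D^\beta,\qquad a=(a_i)_{i\in I}.
\end{equation}
The $c_{\alpha\beta}$ lie in the completion $\OF\langle T\rangle$ of $\OF[T_i:i\in I]$, tend to zero, and do not depend on $\mu$. The map $\delta\mapsto\delta(\mu)$ is a homomorphism to the completion of the algebra generated by the $y_l$ and $D_l$. That completion is a domain, because its reduction is a polynomial ring.

\begin{lemma}\label{kernel}
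Let $\delta\in R$. For all $\mu$ with $\delta(\mu)\ne0$, the kernel of $\delta$ on $V_\mu$ has dimension $O_\delta(\dim V_\mu/m(\mu))$.
\end{lemma}

\begin{proof}
Let $\mathfrak a\subset\OF\langle T\rangle$ be the ideal generated by the $c_{\alpha\beta}$. By the Artin--Rees lemma, $c_{\alpha\beta}\in\varpi\mathfrak a$ for all $(\alpha,\beta)$ outside a finite set. Divide \eqref{operator} by a coefficient of least valuation. The reduction is a non-zero polynomial $\sigma(y,D)$ supported on this finite set, so its degree is bounded independently of $\mu$.

After an unramified extension of $F$ and an affine change of coordinates over $\OF$, we may assume that $\sigma(0,D)$ is non-zero, of degree $e$ say, and contains the monomial $D_1^e$. We claim that no non-zero polynomial $v$ killed by $\delta(\mu)$ is divisible by $y_1^e$.

Suppose that $v$ is one, and scale it so that the numbers $u_\nu=(D^\nu v)(0)$ are integral and not all divisible by $\varpi$. Apply $D^\nu$ to the equation $\delta(\mu)v=0$ and evaluate at $0$. Since $[D_l,y_l]=p$, the terms with $\alpha\ne0$ vanish modulo $\varpi$. Writing $\sigma(0,D)=\sum\sigma_\beta D^\beta$, we get
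\[
\sum_\beta\sigma_\beta\,u_{\nu+\beta}\equiv0\pmod\varpi\qquad\text{for all }\nu .
\]
We have $u_\nu=0$ for $\nu_1<e$, and every monomial of $\sigma(0,D)$ other than $D_1^e$ has $\beta_1<e$. Induction on $\nu_1$ gives $u_\nu\equiv0$ for all $\nu$. This contradiction proves the claim.

Let $\omega=\sum_{i\in I}\omega_i$. There is an integer $c$, depending only on $Z$, such that every affine linear function on the big cell extends to a section of $\cO(c\omega)$. If $m(\mu)>ec$, then $y_1^eV_{\mu-ec\omega}$ is a subspace of $V_\mu$ meeting the kernel trivially. By Weyl's dimension formula its codimension is $O(\dim V_\mu/m(\mu))$. If $m(\mu)\le ec$, the assertion is trivial.
\end{proof}

\begin{proposition}\label{rank}
Let $M$ be a matrix over $R$. The rank of the induced map between powers of $V_\mu$ differs from an integer multiple of $\dim V_\mu$ by $O_M(\dim V_\mu/m(\mu))$.
\end{proposition}

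\begin{proof}
Otherwise there is a sequence $(\mu_\nu)$ for which the rank differs from every integer multiple of $\dim V_{\mu_\nu}$ by more than $\nu\dim V_{\mu_\nu}/m(\mu_\nu)$. Fix a non-principal ultrafilter on the indices, and let
\[
\mathfrak P=\{\delta\in R:\ \delta(\mu_\nu)=0\text{ for almost all }\nu\}.
\]
Each map $\delta\mapsto\delta(\mu_\nu)$ is a homomorphism to a domain. Hence $\mathfrak P$ is a two-sided ideal and $R/\mathfrak P$ is a domain. Being Noetherian, it satisfies both Ore conditions.

Gaussian elimination therefore gives square matrices $M_1,M_2$ over $R$ such that $M_1MM_2$ is diagonal modulo $\mathfrak P$. Here $M_1,M_2$ are products of permutation matrices and of triangular matrices with diagonal entries outside $\mathfrak P$. Let $b$ be the number of diagonal entries of $M_1MM_2$ outside $\mathfrak P$.

Only finitely many elements of $R$ are involved. For almost all $\nu$, those in $\mathfrak P$ act by zero on $V_{\mu_\nu}$, and Lemma~\ref{kernel} applies to the others. So for almost all $\nu$ the rank is $b\dim V_{\mu_\nu}+O(\dim V_{\mu_\nu}/m(\mu_\nu))$, a contradiction.
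\end{proof}

\subsection{A complex independent of the weight}

Call an $\OF$-module \emph{good} if it is torsion-free and complete.

\begin{lemma}\label{good}
\begin{enumerate}
\item If $\mathcal C$ is a complex of good modules and $H^t(\mathcal C/\varpi)=0$, then $H^t(\mathcal C)=0$. In particular, completion preserves quasi-isomorphisms between complexes of torsion-free modules.
\item Let $\mathcal C$ be a bounded complex of good $R$-modules such that all $H^t(\mathcal C/\varpi)$ are finitely generated over $R/\varpi$. Then there is a quasi-isomorphism $P\to\mathcal C$, where $P$ is a bounded above complex of finite free $R$-modules.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A cocycle $z$ can be written $z=dw+\varpi z'$, and $z'$ is again a cocycle. Iterate and sum the series. For the second assertion, apply this to the completed cone.

(2) Suppose that $P$ has been constructed in degrees $>t$, so that the cone $\mathcal D$ satisfies $H^i(\mathcal D/\varpi)=0$ for $i>t$. By (1) we have $H^{t+1}(\mathcal D)=0$. Hence a finite set of generators of $H^t(\mathcal D/\varpi)$ lifts to cocycles of $\mathcal D$. These define $P^t$, its differential and its map to $\mathcal C^t$. The final cone is acyclic modulo $\varpi$, hence acyclic.
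\end{proof}

Extend $\cG$ to an $\OF$-flat coherent sheaf on $\cY$. Cover the formal completion of $\cY$ by finitely many affine opens on whose reductions $f$ lifts to a map into $G$. Let $U={\rm Spf}(A)$ be an intersection of some of them. A \emph{lift} on $U$ is a point $s\in Z(A)$ together with isomorphisms $s^*\cO(\omega_i)\cong\cL_i|_U$, reducing to the given data modulo $p^3$. Lifts exist, because $Z$ is smooth and $A$ is complete.

The group $G(A)$ acts on such data. Any two lifts $s,s'$ satisfy $s'=hs$ for some $h\in G(A)$ with $h\equiv1\pmod{p^3}$. Indeed, the scheme of all $h$ with $s'=hs$ is a torsor under a conjugate of the smooth group $\bigcap\ker\chi_i$, and it has the point $1$ modulo $p^3$. The element $\log h$ lies in $p^2(A\otimes\fh)$. So $h=\exp(\log h)$ is also an element of the completion of $A\otimes R$, congruent to $1$ modulo $p$. This respects products, by the Campbell--Hausdorff formula.

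Embed ${\rm Lie}(Q)$ in $\fg\oplus\mathfrak t$ by $x\mapsto x-\sum d\chi_i(x)t_i$, and let $\fq\subset\fh$ be $p$ times the image. Conjugation gives a subalgebra $\fq_s\subset A\otimes\fh$ for each lift $s$, and $\fq_s$ is a direct summand. Let $\fq_s$ act by zero on $\cG(U)$, and define the good left $R$-module
\[
M_s=\text{the completion of }\ U(A\otimes\fh)\otimes_{U(\fq_s)}\cG(U).
\]
If $s'=hs$ as above, then $u\otimes x\mapsto uh^{-1}\otimes x$ is an isomorphism $M_s\to M_{s'}$ of $R$-modules. If $hs=s$, then $\log h\in p^2\fq_s$ and this map is the identity. Hence these isomorphisms are independent of the choice of $h$, and they satisfy the cocycle condition. Let $\mathcal C$ be the resulting alternating \v Cech complex.

Modulo $\varpi$, the module $M_s$ is $\Sym((A\otimes\fh)/\fq_s)\otimes_A\cG(U)/\varpi$, and the gluing maps are the identity. So $\mathcal C/\varpi$ is the \v Cech complex of a coherent sheaf on $(\cY/\varpi)\times{\rm Spec}(R/\varpi)$. Since $\cY$ is proper, its cohomology is finitely generated over $R/\varpi$. Choose $P\to\mathcal C$ as in Lemma~\ref{good}. Neither complex depends on $\mu$.

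\begin{proposition}\label{complex}
Let $\ell$ be the dimension of the Levi quotient of $Q$, and regard $V_\mu$ as a right $R$-module through the antipode. Then, for all $\mu\in\Lambda_I$,
\[
H^{-\ell}(V_\mu\otimes_RP)\cong H^0(Y,L^\mu\otimes\cG).
\]
\end{proposition}

\begin{proof}
For an $R$-module $M$, let ${\rm CE}(M)=\bigwedge^\bullet\fh\otimes V_\mu^\circ\otimes M$ be the Chevalley--Eilenberg complex, placed in degrees $\le0$. By Shapiro's lemma and Lemma~\ref{good}(1), the complex ${\rm CE}(R)$ is a resolution of $V_\mu^\circ$. Therefore $V_\mu\otimes_RP$ has the same cohomology as the total complex of ${\rm CE}(\mathcal C)[1/p]$.

For the same reasons, the inclusion
\begin{equation}\label{shapiro}
\textstyle\bigwedge^\bullet_A\fq_s\otimes_A\big(V_\mu^\circ\otimes\cG(U)\big)\longrightarrow{\rm CE}(M_s)
\end{equation}
is a quasi-isomorphism. Write $\fq_F=\mathfrak m\oplus\mathfrak u$ for a Levi decomposition. The space $H_0(\mathfrak u,V_\mu)$ is the fiber of $\cO(\mu)$ at the base point. By our choice of the embedding, $\mathfrak m$ acts trivially on it. By Kostant's theorem \cite{Ko}, $\bigoplus_iH_i(\mathfrak u,V_\mu)$ is a multiplicity-free semisimple $\mathfrak m$-module. Non-trivial irreducible finite-dimensional $\mathfrak m$-modules have no homology, so
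\[
H_i(\fq_F,V_\mu)=H_i(\mathfrak m,F)\otimes H_0(\mathfrak u,V_\mu).
\]
This vanishes for $i>\ell$. Moreover, $H_\ell(\mathfrak m,F)$ is a line on which $Q$ acts trivially. After inverting $p$, the homology of \eqref{shapiro} therefore vanishes above degree $\ell$, and in degree $\ell$ it is
\begin{equation}\label{line}
s^*\cO(\mu)\otimes_A\cG(U)[1/p]\cong(\cL^\mu\otimes\cG)(U)[1/p].
\end{equation}

We check that \eqref{line} is compatible with gluing. Let $s'=hs$. Compose the gluing map ${\rm CE}(M_s)\to{\rm CE}(M_{s'})$ with the diagonal action of $h$ on the target. The result is transport of structure by $h$, which respects \eqref{shapiro} and \eqref{line}. The diagonal action is $\exp(\theta)$, where $\theta=d\iota+\iota d$ is the action of $\log h$, by Cartan's formula. Since $\theta$ is divisible by $p^2$, the series $\iota\sum_{i\ge0}\theta^i/(i+1)!$ converges. It is a homotopy between $\exp(\theta)$ and the identity. This proves the compatibility.

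Now consider the spectral sequence of the double complex ${\rm CE}(\mathcal C)[1/p]$, taking Lie algebra homology first. The lowest total degree is $-\ell$, and the cohomology in this degree is the \v Cech $H^0$ of the modules \eqref{line}. By formal GAGA it equals $H^0(Y,L^\mu\otimes\cG)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{discrete}]
By Proposition~\ref{complex}, the number $h^0(Y,L^\mu\otimes\cG)$ equals ${\rm rank}(P^{-\ell})\dim V_\mu$ minus the ranks of two fixed matrices over $R$ acting on powers of $V_\mu$. Apply Proposition~\ref{rank} to both.
\end{proof}

\section{Plancherel measure and limit multiplicities}\label{sec4}

In this section we show that the integers $b(\mu)$ attached to cusp forms vanish for large $m(\mu)$. Fix $\Gamma=\Gamma(N)$ with $N\ge3$, and a weight $\tau$ with $1\le\tau_n\le n$. For $\mu\in\Lambda_I$ put
\[
\lambda=\tau+\mu,\qquad j=\max_{i\in I}a_i,
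\]
and choose $r\in I$ with $a_r=j$. Note that $1\le r\le n-1$.

\subsection{Matrix coefficients of lowest weight modules}

Let $g\in G(\R)$ act on $\R^{2n}=\C^n$ by $w\mapsto\alpha w+\beta\bar w$. Then $|\alpha w|^2-|\beta\bar w|^2=|w|^2$, and $K={\rm U}(n)$ is the subgroup $\beta=0$. The matrix $\kappa(g)=(\alpha^*)^{-1}$ is a contraction. Let $\Delta_i(g)$ be its upper left $i\times i$ minor, so that $|\Delta_i|\le1$.

Suppose that $\pi_\lambda$ is unitary, and let $v$ be a unit extremal vector of its minimal $K$-type. The compression of $\pi_\lambda(g)$ to this $K$-type is the action of the middle factor in the Harish-Chandra decomposition of $g$. Hence, for a suitable choice of $v$, the coefficient $\varphi(g)=\langle\pi_\lambda(g)v,v\rangle$ has absolute value
\[
\psi_\lambda(g)=\prod_{i=1}^n|\Delta_i(g)|^{\lambda_i-\lambda_{i+1}}.
\]
The function $\psi_\nu$ makes sense for every non-increasing $\nu\in\R^n$ with integral differences. For $\nu_n>n$, Harish-Chandra's formula for the formal degree on the universal cover \cite{HC} states that
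\begin{equation}\label{formal}
\int_{G(\R)}\psi_\nu^2=\frac{c_G}{d(\nu)},\qquad d(\nu)=\prod_{i<l}(\nu_i-\nu_l+l-i)\prod_{i\le l}(\nu_i+\nu_l-i-l).
\end{equation}

\begin{lemma}\label{ball}
For $0<\varepsilon<1$ there is a compact bi-$K$-invariant set $B\subset G(\R)$, independent of $\mu$, such that $J=\int_B\psi_\lambda^2$ satisfies $J^{-1}\ll_\tau\varepsilon\dim V_\mu$.
\end{lemma}

\begin{proof}
Put $\nu(t)=\lambda+(n-\tau_n+t)\omega_n$. The function $u=|\det\alpha|^2\ge1$ is proper and bi-$K$-invariant, and $\psi_{\nu(t)}^2=\psi_{\nu(0)}^2u^{-t}\le\psi_\lambda^2$ for $t\ge0$. Let $B=\{u\le u_0\}$. By \eqref{formal},
\[
J\ge\frac{c_G}{d(\nu(2\varepsilon))}-u_0^{-\varepsilon}\frac{c_G}{d(\nu(\varepsilon))}.
\]
Comparing factors gives $d(\nu(2\varepsilon))\le2^{n^2}d(\nu(\varepsilon))$. So $J\ge c_G/(2d(\nu(2\varepsilon)))$ if $u_0^\varepsilon=2^{n^2+1}$. The factor of $d(\nu(2\varepsilon))$ with $i=l=n$ is $4\varepsilon$. Every other factor is at most a constant times the corresponding factor in Weyl's formula for $\dim V_\mu$.
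\end{proof}

Let $W=\C^r\subset\C^n$. We measure distances between subspaces in the real Grassmannian. Put $\phi=1_B\varphi$ and
\[
H(x)=\int_{G(\R)}|\phi(xy)\phi(y)|\,dy .
\]

\begin{lemma}\label{concentration}
The function $H$ is supported on $BB^{-1}$ and satisfies $H\le J$. Moreover, $H(x)\ll_Be^{-\sqrt j}$ unless $\dist(xW,W)\ll_Bj^{-1/4}$.
\end{lemma}

\begin{proof}
The first assertion follows from the Cauchy--Schwarz inequality. Let $y\in B$ satisfy $|\Delta_r(y)|\ge1-\eta$. Then all singular values of the upper left $r\times r$ block of $\kappa(y)$ are at least $1-\eta$. For a unit vector $w\in W$, put $w'=\alpha^{-1}w=\kappa(y)^*w$. This vector has norm at most $1$, and its projection to $W$ has norm at least $1-\eta$. Hence
\[
\dist(w',W)^2\le2\eta,\qquad|yw'-w|^2=1-|w'|^2\le2\eta .
\]
It follows that $\dist(yW,W)\ll_B\sqrt\eta$.

Take $\eta=j^{-1/2}$. Since $|\phi|\le|\Delta_r|^j$, the integrand defining $H(x)$ is at most $e^{-\sqrt j}$ unless both $yW$ and $xyW$ are within $O_B(j^{-1/4})$ of $W$. In that case so is $xW$.
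\end{proof}

\subsection{A limit multiplicity formula}

\begin{proposition}\label{limit}
We have $\dim S_{\tau+\mu}(\Gamma)/\dim V_\mu\to0$ as $j\to\infty$.
\end{proposition}

\begin{proof}
Let $s=\dim S_\lambda(\Gamma)$, and assume $s>0$. The cuspidal part of $L^2(\Gamma\backslash G(\R))$ contains $s$ orthogonal copies of $\pi_\lambda$. Let $\Phi_1,\dots,\Phi_s$ be the images of $v$. Fix $\varepsilon$, and let $B$ and $J$ be as in Lemma~\ref{ball}.

\emph{Step 1: a pointwise bound.} The operator $w\mapsto\int_B\langle w,\pi_\lambda(x)v\rangle\pi_\lambda(x)v\,dx$ commutes with $K$. The minimal $K$-type occurs once, so this operator multiplies $v$ by $J$. Thus $J\Phi_i(g)$ is the inner product of $\Phi_i$ with the function $y\mapsto\sum_\gamma\phi(g^{-1}\gamma y)$. Bessel's inequality and unfolding give
\begin{equation}\label{bessel}
J^2\sum_{i=1}^s|\Phi_i(g)|^2\le\sum_{\gamma\in\Gamma}H(g^{-1}\gamma g).
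\end{equation}

\emph{Step 2: truncation.} Let $\mathfrak S$ be a Siegel set for $G(\Z)$, with elements $g=uak$. Finitely many $G(\Z)$-translates of $\mathfrak S$ cover $\Gamma\backslash G(\R)$. Since $\Gamma$ is normal in $G(\Z)$, they can all be treated alike. Let $\mathfrak S_j$ be the subset where $\vartheta(a)\le j^2$ for all simple roots $\vartheta$.

Suppose that $\vartheta(a)>j^2$, and let $U_\vartheta$ be the unipotent radical of the corresponding maximal parabolic subgroup. Then ${\rm Ad}(g^{-1})$ has norm $O(j^{-2})$ on ${\rm Lie}(U_\vartheta)$. The constant term of $\Phi_i$ along $U_\vartheta$ is zero. Apply the Poincar\'e inequality on the compact manifold $(\Gamma\cap U_\vartheta)\backslash U_\vartheta(\R)$ and integrate over $g$. This gives
\[
\int_{\mathfrak S\setminus\mathfrak S_j}|\Phi_i|^2\ll j^{-4}\sum_x\|x\Phi_i\|^2\ll j^{-2},
\]
where $x$ runs through an orthonormal basis of ${\rm Lie}(G(\R))$. For the last inequality, note that the Casimir operators of $G(\R)$ and of $K$ act on $\Phi_i$ by scalars of size $O(j^2)$. So for large $j$, \eqref{bessel} yields
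\begin{equation}\label{trace}
sJ^2\ll_\Gamma\int_{\mathfrak S_j}\sum_{\gamma\in\Gamma}H(g^{-1}\gamma g)\,dg .
\end{equation}

Let $B'$ be a compact bi-$K$-invariant set containing $BB^{-1}$ and all $x$ with $\|x-1\|\le1$. Put $\Sigma(g)=g^{-1}\Gamma g\cap B'$. On $\mathfrak S$ we have $\#\Sigma(g)\ll_Ba^{2\rho}$, where $\rho$ is half the sum of the positive roots \cite[I.2.4]{MW}. The Haar measure is $a^{-2\rho}du\,da\,dk$, so
\begin{equation}\label{log}
\int_{\mathfrak S_j}\#\Sigma(g)\,dg\ll_B(\log j)^n .
\end{equation}

\emph{Step 3: the terms $\gamma\ne1$.} We claim that, for some $\delta>0$ and all large $j$,
\begin{equation}\label{claim}
\int_K\sum_{1\ne x\in\Sigma(g)}H(k^{-1}xk)\,dk\ll_B\big(Jj^{-\delta}+e^{-\sqrt j}\big)\,\#\Sigma(g).
\end{equation}
We divide the $x$ according to their distance from the complex scalars $\C\subset{\rm End}_\R(\C^n)$.

Suppose first that $\dist(x,\C)\ge j^{-1/8}$. Let ${\rm pr}_k$ be the orthogonal projection onto $kW$, and put $q_x(k)=\|(1-{\rm pr}_k)\,x\,{\rm pr}_k\|^2$, with the Hilbert--Schmidt norm. Since $1\le r\le n-1$, a real linear map preserving every complex $r$-plane preserves every complex line, and is therefore a complex scalar. Hence $\max_Kq_x\gg\dist(x,\C)^2\ge j^{-1/4}$. The $q_x$ are polynomials of bounded degree on the compact connected group $K$. By the Remez inequality, the set where $q_x\ll_Bj^{-1/2}$ has measure $O_B(j^{-\delta})$ for some $\delta>0$. By Lemma~\ref{concentration}, the contribution of these $x$ satisfies \eqref{claim}.

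Suppose next that $\dist(x,\C)<j^{-1/8}$. The characteristic polynomial of $x$ is integral, so it belongs to a finite set depending only on $B'$. For large $j$ it must therefore have the form $(t-\zeta)^n(t-\bar\zeta)^n$ with $|\zeta|=1$. Then $\zeta$ is a root of unity, and $\zeta=1$ because $N\ge3$. Comparing the trace and determinant of $x$ with those of the nearest scalar gives $\|x-1\|\le\eta$, where $\eta\ll j^{-1/16}$.

Let $\Sigma_\eta=\{x\in\Sigma(g):\|x-1\|\le\eta\}$. If $\Sigma_\eta$ contains an element other than $1$, then some power $x_1$ of that element satisfies $10\eta\le\|\log x_1\|\le12\eta$. For a small constant $c>0$, the sets $x_1^t\Sigma_\eta$ with $0\le t\le c/\eta$ are disjoint subsets of $\Sigma(g)$. In all cases, then, $\#(\Sigma_\eta\setminus\{1\})\ll\eta\,\#\Sigma(g)$. Since $H\le J$, this proves \eqref{claim}.

\emph{Step 4: conclusion.} The set $\mathfrak S_j$ is right $K$-invariant, and $H(1)=J$. By \eqref{trace}, \eqref{log} and \eqref{claim},
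\[
sJ^2\ll_\Gamma J+O_B\Big(\big(Jj^{-\delta}+e^{-\sqrt j}\big)(\log j)^n\Big).
\]
By Lemma~\ref{ball}, $J^{-1}$ grows at most polynomially in $j$. So for $j$ large in terms of $\varepsilon$, we obtain $s\ll_\Gamma J^{-1}\ll_\tau\varepsilon\dim V_\mu$. These constants do not depend on $\varepsilon$.
\end{proof}

\subsection{The power saving}

\begin{theorem}\label{main}
Let $n\ge2$, let $\Gamma$ be a congruence subgroup of $\Sp(2n,\Q)$, and let $\tau$ be a weight with $\tau_n\le n$. Let $I$ be as in Definition~\ref{def}. Then
\[
\dim S_{\tau+\mu}(\Gamma)\ll_{\Gamma,\tau}\frac{\dim V_\mu}{m(\mu)}\qquad\text{for all }\mu\in\Lambda_I .
\]
\end{theorem}

\begin{proof}
We may assume $\tau_n\ge1$. Shrinking $\Gamma$ enlarges the space, so we may also assume $\Gamma=\Gamma(N)$, with $N$ as in Proposition~\ref{model}. Apply Theorem~\ref{discrete} to $\cG=L^\tau(-\partial X)$. By \eqref{sections},
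\[
\Big|\frac{c_N\dim S_{\tau+\mu}(\Gamma)}{\dim V_\mu}-b(\mu)\Big|\le\frac C{m(\mu)} .
\]
By Proposition~\ref{limit}, there is an $m_0$ such that $|b(\mu)|<1$ whenever $m(\mu)\ge m_0$. For these $\mu$ the integer $b(\mu)$ is zero, and the bound follows. For $m(\mu)<m_0$ it follows from Proposition~\ref{limit} alone.
\end{proof}

\begin{corollary}\label{uniform}
We have $\dim S_\lambda(\Gamma)\ll_\Gamma\lambda_1^{n^2-2}$ for all weights $\lambda$ with $1\le\lambda_n\le n$.
\end{corollary}

\begin{proof}
Take $I=\{1,\dots,n-1\}$ and $\tau=\lambda_n\omega_n$; there are only $n$ such $\tau$. Weyl's formula for $\dim V_\mu$ has $n^2$ factors, each $O(\lambda_1)$. The factor for the long simple root is constant, and another factor equals $m(\mu)$.
\end{proof}

Some special cases are listed below. The last column assumes $n\ge3$.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{lccc}
\toprule
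\text{weight}&(n+j,n,\dots,n)&(n+j,\dots,n+j,n)&(n+j,n+j,n,\dots,n)\\
\midrule
\text{volume bound}&j^{2n-1}&j^{(n^2+3n-4)/2}&j^{4n-5}\\
\text{Theorem~\ref{main}}&j^{2n-2}&j^{(n^2+3n-6)/2}&j^{4n-6}\\
\bottomrule
\end{array}
\]

\begin{remark}
The constants are not effective. They depend on $\Gamma$, so the theorem does not bound the spaces of scalar weight $2$ in \cite{RSY} as the level grows.
\end{remark}

\section{Counting theta lifts}\label{sec5}

In this section we show that the first column of the table is sharp. The forms we construct generalize the Yoshida lifts of degree $2$.

\begin{theorem}\label{sharp}
Let $n\ge2$. There is an $N$ such that, for every congruence subgroup $\Gamma\subset\Gamma(N)$,
\[
\dim S_{\det^n\otimes\Sym^j}(\Gamma)\asymp_\Gamma j^{2n-2}\qquad\text{as }j\to\infty .
\]
\end{theorem}

Choose a positive definite rational quadratic space $\mathcal V$ of dimension $2n$ such that $\SO(\mathcal V)$ is quasi-split at all finite places. To obtain one, take a non-square discriminant and adjust the Hasse invariant at a prime where it remains a non-square. Put $O={\rm O}(\mathcal V)$. For an irreducible representation $\sigma_v$ of $O(\Q_v)$, let $r(\sigma_v)$ be the least $r$ for which its theta lift to $\Sp(2r,\Q_v)$ is non-zero. The lift is then non-zero for all larger $r$. Besides Howe duality \cite{GT}, we use the following results.
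\begin{enumerate}
\item[(a)] For finite $v$, we have $r(\sigma_v)+r(\sigma_v\otimes\det)=2n$ \cite{SZ}. The lifts to $\Sp(2n,\Q_v)$ of the members of one Bernstein component lie in finitely many Bernstein components \cite{Ku}.
\item[(b)] For unramified data, a spherical $\sigma_v$ has a non-zero spherical lift to $\Sp(2n,\Q_v)$. If $\mathcal V$ is split at $v$ and $r(\sigma_v)<n$, then $1$ is a Satake eigenvalue of $\sigma_v$ \cite{Ra,Ku}.
\item[(c)] The representation $\mathcal H_j$ of $O(\R)$ on harmonic polynomials of degree $j$ lifts to the lowest weight module of weight $(n+j,n,\dots,n)$ \cite{KV}.
\item[(d)] An automorphic representation of $\SO(\mathcal V)$ has an Arthur parameter $\boxplus\,\Pi_i[d_i]$, with $\Pi_i$ self-dual and cuspidal on general linear groups, which matches its Satake parameters at the unramified places \cite{Ar,Ta}.
\item[(e)] Let $\sigma$ be an irreducible space of automorphic forms on $O(\A)$ whose lifts to $\Sp(2r)$ vanish for $r<n$. If all local lifts to $\Sp(2n)$ are non-zero and the standard $L$-function of $\sigma$ does not vanish at $1$, then the lift of $\sigma$ to $\Sp(2n)$ is non-zero and cuspidal \cite{GQT}.
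\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{sharp}]
The upper bound is Theorem~\ref{main} for $I=\{1\}$, since $\dim V_{j\omega_1}=\binom{j+2n-1}{2n-1}$.

Fix an open compact subgroup $C=\prod C_v$ of $O(\A_f)$ and a finite set $S$ of primes. We assume that $-1\notin C_v$ for some $v\in S$, and that outside $S$ the data are unramified and $C_v$ is the stabilizer of a self-dual lattice. Choose a prime $q\notin S$ at which $\mathcal V$ is split. Let $\mathcal A_j$ be the space of $O(\Q)$-equivariant maps $O(\A_f)/C\to\mathcal H_j$.

By the Satake isomorphism, there is a non-zero spherical Hecke operator $T$ at $q$ whose eigenvalue on a representation with Satake eigenvalues $w_1,\dots,w_{2n}$ is
\begin{equation}\label{satake}
\prod_i(1-w_i)\prod_{i\ne l}(w_i-qw_l).
\end{equation}
The trace of $T^*T$ on $\mathcal A_j$ is a finite sum $\sum c_\gamma\,{\rm tr}(\gamma\,|\,\mathcal H_j)$, with $\gamma$ and $c_\gamma$ independent of $j$. Here $c_1>0$, and $\gamma=-1$ does not occur. From the identity
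\[
\sum_j{\rm tr}(\gamma\,|\,\mathcal H_j)\,t^j=\frac{1-t^2}{\det(1-t\gamma)}
\]
we see that $\dim\mathcal H_j\asymp j^{2n-2}$, and that ${\rm tr}(\gamma\,|\,\mathcal H_j)\ll j^{2n-3}$ for $\gamma\ne\pm1$. The norm of $T$ is bounded independently of $j$. Hence $T$ has rank $\gg j^{2n-2}$ on $\mathcal A_j$.

By uniform admissibility \cite{Be}, the dimensions of the spaces $\sigma_f^C$ are bounded. So there are $\gg j^{2n-2}$ automorphic representations $\sigma$, counted with multiplicity, such that $\sigma_\infty=\mathcal H_j$, $\sigma_f^C\ne0$, and \eqref{satake} is non-zero.

Let $\sigma$ be one of them, and apply (d) to a constituent of its restriction to $\SO(\mathcal V)$. The second product in \eqref{satake} forces all $d_i=1$, and the first shows that no $\Pi_i$ is the trivial character. By \cite{JS}, each partial $L$-function $L^S(s,\Pi_i)$ is finite and non-zero at $s=1$. Local factors have no zeros, so the standard $L$-function of $\sigma$ does not vanish at $1$. The same holds for the twists of $\sigma$ by products of local determinant characters.

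By (a), (b) and \eqref{satake}, we have $r(\sigma_q)=r(\sigma_q\otimes\det)=n$. At each $v\in S$, twist $\sigma_v$ by $\det$ if necessary to arrange that $r(\sigma_v)\le n$. If the number of twists is odd, twist at $q$ as well. The resulting representation $\sigma'$ is automorphic, and all its local lifts to $\Sp(2n)$ are non-zero. Its global lifts to $\Sp(2r)$ for $r<n$ vanish, because of the place $q$.

By (e), every automorphic realization of $\sigma'$ has a non-zero cuspidal lift, isomorphic to the product $\pi$ of the local lifts. The lift depends linearly on the realization, so the cuspidal multiplicity of $\pi$ is at least the multiplicity of $\sigma'$. The map $\sigma\mapsto\sigma'$ has fibers of size at most $2^{\#S+1}$, and $\sigma'\mapsto\pi$ is injective by Howe duality. By (a) and (b), every such $\pi$ has non-zero vectors of one principal level $N$, independent of $j$. By (c), these vectors give $\gg j^{2n-2}$ linearly independent elements of $S_{\det^n\otimes\Sym^j}(\Gamma(N))$.
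\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} K. Ardakov and S. Wadsley, On irreducible representations of compact $p$-adic analytic groups, \emph{Ann. of Math.} 178 (2013).
\bibitem{Ar} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloquium Publications 61, 2013.
\bibitem{Be} J. Bernstein, All reductive $p$-adic groups are tame, \emph{Funct. Anal. Appl.} 8 (1974).
\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, Modularity theorems for abelian surfaces, arXiv:2502.20645.
\bibitem{CE} F. Calegari and M. Emerton, Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms, \emph{Ann. of Math.} 170 (2009).
\bibitem{CG} F. Cl\'ery and G. van der Geer, On vector-valued Siegel modular forms of degree 2 and weight $(j,2)$, with two appendices by G. Chenevier, \emph{Doc. Math.} 23 (2018).
\bibitem{DW} D. DeGeorge and N. Wallach, Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$, \emph{Ann. of Math.} 107 (1978).
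\bibitem{Du} W. Duke, The dimension of the space of cusp forms of weight one, \emph{Int. Math. Res. Not.} (1995).
\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{Fu} W. Fu, Sharp bounds for multiplicities of Bianchi modular forms, \emph{Ann. of Math.} 200 (2024).
\bibitem{GQT} W. T. Gan, Y. Qiu and S. Takeda, The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula, \emph{Invent. Math.} 198 (2014).
\bibitem{GT} W. T. Gan and S. Takeda, A proof of the Howe duality conjecture, \emph{J. Amer. Math. Soc.} 29 (2016).
\bibitem{HC} Harish-Chandra, Representations of semisimple Lie groups VI, \emph{Amer. J. Math.} 78 (1956).
\bibitem{Ha} M. Harris, $p$-adic representations arising from descent on abelian varieties, \emph{Compositio Math.} 39 (1979); correction, 121 (2000).
\bibitem{JS} H. Jacquet and J. Shalika, A non-vanishing theorem for zeta functions of $\GL_n$, \emph{Invent. Math.} 38 (1976).
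\bibitem{KV} M. Kashiwara and M. Vergne, On the Segal--Shale--Weil representations and harmonic polynomials, \emph{Invent. Math.} 44 (1978).
\bibitem{Ko} B. Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem, \emph{Ann. of Math.} 74 (1961).
\bibitem{Ku} S. Kudla, On the local theta-correspondence, \emph{Invent. Math.} 83 (1986).
\bibitem{Ma} S. Marshall, Bounds for the multiplicities of cohomological automorphic forms on $\GL_2$, \emph{Ann. of Math.} 175 (2012).
\bibitem{MW} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge University Press, 1995.
\bibitem{Pan} L. Pan, On locally analytic vectors of the completed cohomology of modular curves, \emph{Forum Math. Pi} 10 (2022).
\bibitem{PS} V. Pilloni and B. Stroh, Cohomologie coh\'erente et repr\'esentations galoisiennes, \emph{Ann. Math. Qu\'e.} 40 (2016).
\bibitem{Ra} S. Rallis, Langlands' functoriality and the Weil representation, \emph{Amer. J. Math.} 104 (1982).
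\bibitem{RSY} M. Roy, R. Schmidt and S. Yi, On counting cuspidal automorphic representations for ${\rm GSp}(4)$, \emph{Forum Math.} 33 (2021).
\bibitem{Sch} P. Scholze, On torsion in the cohomology of locally symmetric varieties, \emph{Ann. of Math.} 182 (2015).
\bibitem{Shin} S. W. Shin, Automorphic Plancherel density theorem, \emph{Israel J. Math.} 192 (2012).
\bibitem{SZ} B. Sun and C.-B. Zhu, Conservation relations for local theta correspondence, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{Ta} O. Ta\"ibi, Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups, \emph{J. Eur. Math. Soc.} 21 (2019).
\end{thebibliography}

\end{document}
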